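\documentclass{amsart}
\usepackage{amssymb,amsbsy}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\la{\lambda}
\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\kk{\mathbf{k}}
\def\ii{\mathrm{i}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\bb{\mathbf{b}}
\def\bc{\mathbf{c}}
\def\bd{\mathbf{d}}
\def\Tr{\mathrm{Tr}}
\def\Rea{\mathrm{Re}}
\newcommand\bpi{{\boldsymbol{\pi}}}


\begin{document}

\title{Parabolic subalgebras and traces of lattice extensions of Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marin extended the Hecke algebra of a finite complex reflection group by a lattice of reflection subgroups. We prove, for all groups, lattices and parameters, that these algebras are free over their parabolic subalgebras, satisfy a Mackey formula, and have a symmetrizing trace compatible with these subalgebras. We also prove that their cocenters and centers are free, with explicit bases. For the Hecke algebra itself this establishes the parabolic freeness conjecture of Malle and Rouquier and the parabolic trace conjecture of Brou\'e, Malle and Michel, and it extends theorems of Geck--Pfeiffer and Geck--Rouquier to all complex reflection groups. The proofs rest on shortening paths in the hyperplane complement, and do not use the classification.
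\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $W$ be a finite complex reflection group acting unitarily on a Hermitian space $V$. We write $\cA$ for its set of reflecting hyperplanes, $X$ for their complement, and $B=\pi_1(X/W,x_0)$ for its braid group \cite{BMR}. The pointwise stabilizer $W_H$ of $H\in\cA$ is cyclic, of order $m_H$. Put $R=\Z[a_{H,i},a_{H,0}^{-1}]$, where $0\le i<m_H$ and $a_{wH,i}=a_{H,i}$, and let $\kk$ be any commutative $R$-algebra. The Hecke algebra $\cH_\kk(W)$ is the quotient of $\kk B$ by the relations $\sigma^{m_H}=\sum_i a_{H,i}\sigma^i$, for $\sigma$ a braided reflection around $H$.

The algebras we study were defined by Marin \cite{MARIN}. Let $\cL$ be an admissible lattice. This is a $W$-stable set of subgroups, each generated by some of the $W_H$, which contains the trivial group and all the $W_H$ and is a lattice for inclusion. We write $H\in\la$ when $W_H\subset\la$. The algebra $\kk\cL$ has a basis $(e_\la)$ with $e_\la e_\mu=e_{\la\vee\mu}$. It also has a basis of orthogonal idempotents $(\eps_\la)$, determined by $e_\la=\sum_{\mu\ge\la}\eps_\mu$. In terms of the latter, $\cC_\kk(W,\cL)$ is the quotient of $\kk B\ltimes\kk\cL$ by the relations
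\begin{equation}\label{eq:rel}
\eps_\la\Big(\sigma^{m_H}-\sum_i a_{H,i}\sigma^i\Big)=0\ \text{ if }H\in\la,
\qquad
\eps_\la(\sigma^{m_H}-1)=0\ \text{ if }H\notin\la .
\end{equation}
The Hecke algebra is the direct factor cut out by $\eps_W$.

Marin decomposed $\cC_\kk(W,\cL)$ into matrix algebras over Hecke algebras of normalizers, which were studied further in \cite{GHM,GM}. He deduced that it is free under the freeness conjecture of \cite{BMR}, and symmetric under a strong form of that conjecture together with the trace conjecture of \cite{BMM} (see \cite[Theorems 1.2--1.4]{MARIN}). These hypotheses have since been verified case by case, partly by computer. The trace conjecture was completed by Chavli, Chlouveraki, Pfeiffer and Psaromiligkos \cite{CCPP}, to whom we refer for the history of both problems. So $\cC_\kk(W,\cL)$ is now known to be free and symmetric. We prove that both properties hold relative to every parabolic subalgebra, and we determine all the traces of the algebra.

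Our starting point is a closed formula for a basis and a trace. For $w\in W$, let $\bb_w\in B$ be the path which turns from $x_0$ to $-x_0$ along $e^{\ii\pi t}x_0$ and then goes straight to $wx_0$. Section \ref{sect:straight} says what to do when this segment meets a hyperplane.

\begin{theorem}\label{theo:A}
The elements $\eps_\la\bb_w$, for $\la\in\cL$ and $w\in W$, form a basis of $\cC_\kk(W,\cL)$. The linear form defined by $\tau(\eps_\la\bb_w)=\delta_{w,1}$ is a symmetrizing trace.
\end{theorem}

For a parabolic subgroup $W'$ with braid group $B'$, let $\cC_\kk(W',\cL)$ be the quotient of $\kk B'\ltimes\kk\cL$ by the relations \eqref{eq:rel} for the hyperplanes of $W'$. It maps to $\cC_\kk(W,\cL)$, and Theorem \ref{theo:A} applies to it as well.

\begin{theorem}\label{theo:B}
Let $W_1,W_2$ be parabolic subgroups of $W$. Put $\cC=\cC_\kk(W,\cL)$ and $\cC_i=\cC_\kk(W_i,\cL)$.
\begin{enumerate}
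\item As a left or right $\cC_1$-module, $\cC$ is free of rank $[W:W_1]$, with a basis made of elements of $B$.
\item There is an isomorphism of $(\cC_1,\cC_2)$-bimodules
$$
\cC\simeq\bigoplus_{w\in W_1\backslash W/W_2}\cC_1\otimes_{\cC_w}\cC_2,
\qquad \cC_w=\cC_\kk(W_1\cap wW_2w^{-1},\cL).
$$
\item The trace $\tau$ of $\cC$ restricts to the trace $\tau$ of $\cC_1$.
\end{enumerate}
\end{theorem}

For $\cH_R(W)$, statement (1) was conjectured by Malle and Rouquier \cite[Conjecture 2.1]{MR}, and statement (3) by Brou\'e, Malle and Michel \cite[\S 2.1]{BMM}. They were known for Coxeter groups and in a number of other cases, see \cite{CHCH} and the lists in \cite[\S 2.3]{CCPP}. A Mackey formula as in (2) is classical for Coxeter groups, and was proved for $G(r,1,n)$ in \cite{KMW}.

To describe all traces we need other lifts $\bc_w\in B$ of the elements $w\in W$. They are given by the paths $t\mapsto w^tx$, where $x$ is a sum of generic eigenvectors of $w$ of rapidly decreasing sizes (see section \ref{sect:cocenter}).

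\begin{theorem}\label{theo:C}
Let $\cC=\cC_\kk(W,\cL)$, and let $(\la,w)$ run over representatives of the $W$-orbits of pairs in $\cL\times W$ such that $w\la=\la$. The elements $\eps_\la\bc_w$ form a $\kk$-basis of the cocenter $\cC/[\cC,\cC]$. The center of $\cC$ is free of the same rank, and
$$
Z(\cC_\kk(W,\cL))=\kk\otimes_R Z(\cC_R(W,\cL)).
$$
\end{theorem}

For Hecke algebras of Coxeter groups, such statements are due to Geck and Pfeiffer and to Geck and Rouquier (see \cite[\S 8.2]{GP} and \cite{GR}). Hu and Shi treated $G(r,1,n)$ \cite{HS}. Chavli and Pfeiffer computed integral bases of the center for eight groups of rank $2$, and conjectured that their construction works in general \cite{CHPF}. Whether the dimension of the center depends on the parameters is asked for $G(r,p,n)$ in \cite{HW}. To our knowledge Theorems \ref{theo:B} and \ref{theo:C} are new already for Hecke algebras.

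The method is to shorten paths. When a path is pulled across a hyperplane, the Hecke relation produces extra paths with a corner, and these can be shortened further. Hence straight paths span. The trace is the coefficient of the longest one.

We have borrowed several ideas. Linear independence comes from the monodromy argument of \cite{BMR}. The use of the displacement function of $w$ and of its ordered eigenspaces goes back, for Coxeter groups, to He and Nie \cite{HN}, and the $\bc_w$ are modelled on their elements in good position. Morse theory on path spaces has been related to Hecke algebras of type $A$ in \cite{HKTY}. Finally, the preprint \cite{CHAT} mentions a uniform construction of bases of Hecke algebras. We have not been able to compare it with ours, and we claim no priority on that point.

\section{Structure}

\subsection{Hecke data}\label{sect:data}

In order to cover normalizers and to argue by induction, we work in a wider setting. A \emph{Hecke datum} $D=(V,G,\cA,P)$ over $\kk$ consists of
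\begin{itemize}
\item a finite group $G$ of unitary transformations of a Hermitian space $V$;
\item a finite $G$-stable set $\cA$ of linear hyperplanes, such that $G$ acts freely on their complement $X$;
\item monic polynomials $P_H=P_{gH}$ over $\kk$ with invertible constant term, the degree of $P_H$ being the order $m_H\ge 1$ of the pointwise stabilizer $G_H$ of $H$.
\end{itemize}
We fix an equation $\alpha_H$ of each $H\in\cA$. Paths are piecewise $C^1$ and are composed from left to right. Let $p$ lie on $H$ and on no other hyperplane, and let $\nu\ne0$ be small and orthogonal to $H$. A \emph{braided reflection} around $H$ is a loop in $X/G$ which follows a path of $X$ to $p+\nu$, runs along the arc $p+e^{2\ii\pi t/m_H}\nu$, and goes back.

Linearize the fundamental groupoid of $X/G$ over $\kk$, and impose $P_H(\sigma)=0$ for all braided reflections. For $x,y\in X$, let $\cH_D(x,y)$ be the resulting module of morphisms from the image of $x$ to the image of $y$. It is spanned by the paths of $X$ from $x$ to the points of $Gy$, and composition with any path is bijective. The Hecke algebra of $D$ is $\cH_D=\cH_D(x_0,x_0)$. If $\cA=\emptyset$, then $G=1$, all these modules equal $\kk$, and our statements are trivial. We therefore assume $\cA\neq\emptyset$ in the proofs.

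For $v\in V$, let $G_v$ be its stabilizer and $\cA_v$ the set of hyperplanes containing it. Let $U_v$ be the set of $z$ such that the segment $[v,z]$ meets no hyperplane outside $\cA_v$. It is an open $G_v$-stable neighbourhood of $v$. Homotheties with center $v$ show that the inclusion of $U_v\cap X$ in $V\setminus\bigcup\cA_v$ is an equivalence on fundamental groupoids.

If $v\ne0$, let $q:V\to v^\perp$ be the orthogonal projection and $X_v=v^\perp\setminus\bigcup\cA_v$. Then $q:U_v\cap X\to X_v$ is also such an equivalence, and it is $G_v$-equivariant. The group $G_v$ acts freely on $X_v$, because $v+y\in X$ for small $y\in X_v$. We get a Hecke datum $D_v$ on $v^\perp$, with group $G_v$ and the same $P_H$. Since $G_H\subset G_v$ for $H\in\cA_v$, its braided reflections lift to braided reflections of $D$. Hence, for $z,z'\in U_v\cap X$, lifting paths to $U_v\cap X$ defines a linear map
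\begin{equation}\label{eq:local}
\cH_{D_v}(qz,qz')\longrightarrow\cH_D(z,z').
\end{equation}

\subsection{Straight paths}\label{sect:straight}

For $x,y\in X$, the segment $[x,y]$ meets $H$ if and only if $\alpha_H(y)/\alpha_H(x)$ is a negative real number. So, for all small $\delta>0$, the path
\begin{equation}\label{eq:straight}
t\mapsto e^{-\ii\delta t}\big((1-t)x+te^{\ii\delta}y\big),\qquad 0\le t\le1,
\end{equation}
lies in $X$. Its homotopy class does not depend on $\delta$, and we denote it by $T(x,y)$. It is also the class of the small rotation from $x$ to $e^{-\ii\delta}x$ followed by $[e^{-\ii\delta}x,y]$. It is the class of $[x,y]$ whenever this segment lies in $X$.

We write $\rho_\pm$ for the half-turn $t\mapsto e^{\pm\ii\pi t}x$, whatever its origin $x$. We have $T(x,-x)=\rho_-$, and $\gamma\rho_\pm=\rho_\pm(-\gamma)$ for every path $\gamma$. For $g\in G$ we put
$$
\bb_g=\rho_+\,T(-x_0,gx_0)=T(x_0,-gx_0)\,\rho_+ ,
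$$
so that $\bb_1=1$.

Let $d(x,y)\in[0,\pi]$ be the angle between two non-zero vectors, given by $|x||y|\cos d(x,y)=\Rea\langle x,y\rangle$. The \emph{length} $\ell(\gamma)$ of a path is the length of its radial projection to the unit sphere. The path \eqref{eq:straight} has length at most $d(x,y)+2\delta$.

\begin{theorem}\label{theo:straight}
For all $x,y\in X$, the $T(x,gy)$, $g\in G$, form a basis of $\cH_D(x,y)$. A path of length $\ell$ from $x$ to a point of $Gy$ is a linear combination of those $T(x,gy)$ for which $d(x,gy)\le\ell$.
\end{theorem}

\subsection{Proof of the straightening theorem}

Fix an orbit $O=Gy\subset X$. When $z'$ is close to $z\in X$, we identify $\cH_D(z',y)$ with $\cH_D(z,y)$ by composing with $[z,z']$. We call $(z,\xi)\in X\times O$ \emph{good} if, for all $z'$ close enough to $z$,
\begin{equation}\label{eq:good}
T(z',\xi)\in\kk^\times\, T(z,\xi)+\sum_{\xi'\in O,\ d(z,\xi')<d(z,\xi)}\kk\,T(z,\xi').
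\end{equation}
This property is unchanged when $z$ is multiplied by a positive number. It holds when $[z,\xi]\subset X$, since then $T(z',\xi)=T(z,\xi)$. Let $F_c(z)$ be the span of the $T(z,\xi)$ with $\xi\in O$ and $d(z,\xi)\le c$.

\begin{lemma}\label{lem:length}
Let $0<r\le\infty$, and assume that all pairs $(z,\xi)\in X\times O$ with $d(z,\xi)<r$ are good.
\begin{enumerate}
\item If $z'$ is close enough to $z$ then, for all $c<r$, the module $F_c(z)$ is spanned by the $T(z',\xi)$ such that $d(z,\xi)\le c$.
\item If $\gamma$ is a path in $X$ from $z_1$ to $z_2$ and $c+\ell(\gamma)<r$, then $\gamma F_c(z_2)\subset F_{c+\ell(\gamma)}(z_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:good}, the two families in (1) are related by a triangular matrix with invertible diagonal. Now let $z'$ lie in a ball of $X$ around $z$ on which (1) holds, and put $e=d(z,z')$. From (1) and the triangle inequality we get $F_c(z')\subset F_{c+e}(z)$ and $F_c(z)\subset F_{c+e}(z')$ whenever $c+e<r$. By compactness, $\gamma$ can be cut into finitely many arcs, each contained in such a ball around one of its two ends. This gives (2).
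\end{proof}

\begin{proposition}\label{prop:good}
Every pair is good.
\end{proposition}

\begin{proof}
We argue by induction on $\dim V$. If $\dim V=1$, then $X=\C^\times$, the group $G$ is cyclic of order $m$, and we may assume that $z$ is a negative multiple of $\xi$. Along $\sigma^jT(z,\xi)$ the argument varies by $-\pi+2\pi j/m$. For $0<j<m$ these paths are therefore the $T(z,\xi')$ with $\xi'\ne\xi$. Moreover $T(z',\xi)$ is either $T(z,\xi)$ or $\sigma^mT(z,\xi)$. So \eqref{eq:good} follows from the Hecke relation, whose constant term is invertible.

Let $\dim V\ge2$, and assume that some pair in $X\times O$ is not good. Let $r$ be the infimum of $d(z,\xi)$ over such pairs, so that Lemma \ref{lem:length} is available for this $r$. There are $\xi\in O$ and unit vectors $z_n\to v$ such that no $(z_n,\xi)$ is good and $d(v,\xi)=r$. We have $r>0$, since otherwise $[z_n,\xi]\subset X$ for large $n$. We shall reach a contradiction by showing that $(z_n,\xi)$ is good for large $n$.

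Put $O'=\{\xi'\in O\mid d(v,\xi')<r\}$, and let $L(z)$ be the span of the $T(z,\xi')$, $\xi'\in O'$. Fix any $c<r$ larger than all the $d(v,\xi')$, $\xi'\in O'$. For $z\in X$ close enough to $v$ we have $L(z)=F_c(z)$, and $d(z,\xi')<d(z,\xi)$ for all $\xi'\in O'$. By Lemma \ref{lem:length}(1), $L(z)$ is locally constant in $z$ near $v$.

Assume first that $r=\pi$. Then $z_n=v$ is a negative multiple of $\xi$, and $O'=O\setminus\{\xi\}$. Let $U\subset X$ be a small ball around $v$. The pair $(z,\xi)$ is good for $z\in U\setminus\R v$, and this set is connected because $\dim V\ge2$. Hence, modulo $L$, the $T(z,\xi)$ with $z\in U\setminus\R v$ are unit multiples of each other. For $z\in U\cap \R v$, the element $T(z,\xi)=T(e^{-\ii\delta}z,\xi)$ is one of them. So $(v,\xi)$ is good.

Assume now that $r<\pi$. Choose a ball $U\subset U_v$ around $v$, and a point $p=(1-s)v+s\xi$ in $U$ with $0<s<1$. For $H\in\cA_v$ we have $\alpha_H(p)=s\alpha_H(\xi)\neq0$, so $p\in X$. Since $d(p,\xi)=r-d(v,p)<r$, the pair $(p,\xi)$ is good. We claim that, for $z\in X$ close enough to $v$ and all $g\in G_v$,
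\begin{equation}\label{eq:factor}
T(z,g\xi)\in\kk^\times\,T(z,gp)\,T(p,\xi)+L(z).
\end{equation}
Replacing $z$ by $g^{-1}z$, we may assume $g=1$. Put $z''=e^{-\ii\delta}z$, with $\delta>0$ small, and $p'=(1-s)z''+s\xi$. The point $p'$ is close to $p$. The triangle with vertices $z'',p,p'$ lies in $U$. It avoids each $H\in\cA_v$, because the values of $\alpha_H$ on it are non-trivial non-negative combinations of $\alpha_H(z'')$ and $\alpha_H(\xi)$, and $[z'',\xi]$ avoids $H$. Therefore
$$
T(z,\xi)=T(z,p)\,[p,p']\,T(p',\xi).
$$
As $(p,\xi)$ is good, $[p,p']T(p',\xi)$ lies in $\kk^\times T(p,\xi)+F_{c_0}(p)$ for some $c_0<d(p,\xi)$ independent of $z$. We have $c_0+d(v,p)<r$, so we may take $c>c_0+d(v,p)$. Then Lemma \ref{lem:length}(2) gives $T(z,p)F_{c_0}(p)\subset F_c(z)=L(z)$ for $z$ close to $v$. This proves \eqref{eq:factor}.

By induction, the pair $(qz,qp)$ is good for $D_v$. The projection $q$ commutes with the construction \eqref{eq:straight}, and for $g\in G_v$ we have
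$$
\Rea\langle qz,g\,qp-qp\rangle=s\,\Rea\langle z,g\xi-\xi\rangle .
$$
Applying \eqref{eq:local} we obtain, for $z'$ close to $z$,
$$
T(z',p)\in\kk^\times\,T(z,p)+\sum_{g\in G_v,\ d(z,g\xi)<d(z,\xi)}\kk\,T(z,gp).
$$
Multiply on the right by $T(p,\xi)$, and use \eqref{eq:factor} at $z$ and at $z'$. This gives \eqref{eq:good} for every $z\in X$ close enough to $v$, which is the required contradiction.
\end{proof}

The constant path at $\xi\in O$ belongs to $F_0(\xi)$. So Lemma \ref{lem:length}(2), with $r=\infty$, proves the second assertion of Theorem \ref{theo:straight}. In particular the $T(x,gy)$ span.

It remains to prove their independence. Since $\cH_D(x,y)$ commutes with base change, we may assume that the coefficients of the $P_H$ are indeterminates over $\Z$, with the constant terms inverted. We follow \cite[\S 4]{BMR}. Let $s_H$ be the generator of $G_H$ with determinant $e^{2\ii\pi/m_H}$. Given complex numbers $c_{H,j}=c_{gH,j}$ for $0\le j<m_H$, let $A_H\in\C G_H$ act by $c_{H,j}$ wherever $s_H$ acts by $e^{2\ii\pi j/m_H}$. The form
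$$
\omega=\sum_{H\in\cA} A_H\,\frac{d\alpha_H}{\alpha_H}
$$
satisfies $g^*\omega=g\omega g^{-1}$. It is integrable by Kohno's criterion: for every subspace $Z$ of codimension $2$, the sum $\sum_{H\supset Z}A_H$ commutes with each of its terms, because it commutes with $G_H$ for $H\supset Z$.

For a path $\gamma$ from $x$ to $gy$, solve $df=f\omega$ along $\gamma$ with initial value $1$. Let $\Phi_c(\gamma)\in\C G$ be the final value of $f$ multiplied on the right by $g$. The map $\Phi_c$ is multiplicative and continuous in $c$, and $\Phi_0(\gamma)=g$. For small $c$ the residues $A_H$ are non-resonant, so a braided reflection around $H$ is sent to a conjugate of $\exp(2\ii\pi A_H/m_H)s_H$. Thus $\Phi_c$ factors through the specialization
$$
P_H(u)=\prod_j\big(u-e^{2\ii\pi(j+c_{H,j})/m_H}\big).
$$
As $c$ ranges over a neighbourhood of $0$, these specializations fill an open set of complex parameters. For small $c$ the $\Phi_c(T(x,gy))$ are linearly independent. So the coefficients of a linear relation between the $T(x,gy)$ vanish on an open set, and hence are zero. This completes the proof of Theorem \ref{theo:straight}.

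\subsection{Bases of lattice extensions}\label{sect:lattice}

From now on we only use that $\cL$ is a finite $W$-set, with a $W$-invariant relation $H\in\la$ which implies that $W_H$ fixes $\la$. This setting is inherited by parabolic subgroups. A one-point set related to all hyperplanes gives the Hecke algebra. We abbreviate $\cC=\cC_\kk(W,\cL)$.

Let $N_\la\subset W$ be the stabilizer of $\la$. By Steinberg's theorem \cite{ST}, the stabilizer in $W$ of a vector is generated by the reflections it contains, so $W$ acts freely on $X$. Define a Hecke datum $D_\la=(V,N_\la,\cA,P)$ by
$$
P_H(u)=u^{m_H}-\sum_ia_{H,i}u^i\ \text{ if }H\in\la,
\qquad
P_H(u)=u^{|N_\la\cap W_H|}-1\ \text{ if }H\notin\la .
$$
Its Hecke algebra is the algebra $\kk\tilde H_\la$ of \cite{MARIN}. Marin's structure theorem reads
\begin{equation}\label{eq:marin}
\eps_\la\cC\eps_\la=\cH_{D_\la},
\qquad
\cC\simeq\bigoplus_{\la\in\cL/W}\mathrm{Mat}_{[W:N_\la]}(\cH_{D_\la}).
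\end{equation}
His proof applies in our setting, and we recall it. The corner of $\kk B\ltimes\kk\cL$ at $\eps_\la$ is the group algebra of $\pi_1(X/N_\la,x_0)$. Each relator in \eqref{eq:rel} lies in such a corner, and conjugation by $B$ permutes the relators. So the ideal they generate meets the corner at $\eps_\la$ in the ideal defining $\cH_{D_\la}$. The matrix decomposition follows, because the $\eps_\la$ of one orbit are conjugate under $B$.

\begin{proposition}\label{prop:basis}
Let $\beta$ be a path in $X$ from $x_0$ to $x$, and $\beta'$ a path in $X$ from $y$ to $x_0$. The elements $\eps_\la\,\beta\,T(x,wy)\,\beta'$, for $\la\in\cL$ and $w\in W$, form a basis of $\cC$.
\end{proposition}

\begin{proof}
The module $\eps_\la\cC$ is the direct sum of the $\eps_\la\cC\eps_{u^{-1}\la}$ for $u\in N_\la\backslash W$. Right multiplication by a braid above $u$ maps $\eps_\la\cC\eps_\la$ bijectively to this summand. The summand is thereby identified with $\cH_{D_\la}(x_0,ux_0)$, a path $\gamma$ corresponding to $\eps_\la\gamma$. Now apply Theorem \ref{theo:straight} to $\cH_{D_\la}(x,uy)$.
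\end{proof}

Taking $\beta$ constant, $y=-x_0$ and $\beta'=\rho_+$, we get the basis of Theorem \ref{theo:A}.

\subsection{Parabolic subalgebras}

Let $W'=W_v$ be a parabolic subgroup. By section \ref{sect:data}, its braid group $B'$ is the fundamental group of $(U_v\cap X)/W'$. A path in $X$ from $x_0$ to $U_v\cap X$ thus defines the usual morphism $B'\to B$, and a morphism $\cC_\kk(W',\cL)\to\cC$. Changing the path, or moving $v$ in the connected set of vectors with stabilizer $W'$, conjugates this morphism by a pure braid. Such a change does not affect Theorem \ref{theo:B}.

\begin{proof}[Proof of Theorem \ref{theo:B}, (1) and (2)]
Write $W_i=W_{v_i}$. Multiplying $v_2$ by a generic complex number, we may assume that, for every $w\in W$, each hyperplane meeting $[v_1,wv_2]$ contains one of its ends. Take $x_i\in X$ very close to $v_i$. Let $\beta_i$ be a path in $X$ from $x_0$ to $x_i$, defining the morphism $B_i\to B$.

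Let $w$ represent a double coset, and let $m$ be the midpoint of $[v_1,wv_2]$. Then $[v_1,m]\subset U_{v_1}$ and $[m,wv_2]\subset U_{wv_2}$. A hyperplane through $m$ contains both ends of the segment, so $W_m=W_1\cap wW_2w^{-1}$ by Steinberg's theorem. Choose a ball $U$ around $m$ inside $U_m\cap U_{v_1}\cap U_{wv_2}$, and a point $z\in U\cap X$. Choose a path $\gamma_1$ from $x_1$ to $z$ in $U_{v_1}\cap X$, and a path $\gamma_2$ from $z$ to $wx_2$ in $U_{wv_2}\cap X$. Put
$$
\bd_w=\beta_1\gamma_1\gamma_2\beta_2^{-1}\in B .
$$
The braid group of $W_m$ is the fundamental group of $(U\cap X)/W_m$. Transport along $\gamma_1$ and along $\gamma_2$ gives parabolic morphisms $j_1:\cC_w\to\cC_1$ and $j_2:\cC_w\to\cC_2$, where $j_1(\eps_\la)=\eps_\la$ and $j_2(\eps_\la)=\eps_{w^{-1}\la}$. By construction $j_1(h)\bd_w=\bd_wj_2(h)$ in $\cC$. We get a morphism of bimodules
\begin{equation}\label{eq:mackey}
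\bigoplus_w\cC_1\otimes_{\cC_w}\cC_2\longrightarrow\cC,
\qquad h_1\otimes h_2\mapsto h_1\bd_wh_2 .
\end{equation}

Let $w_i\in W_i$. In $X/W$ we have $T(x_1,w_1ww_2x_2)=T(w_1^{-1}x_1,ww_2x_2)$, and the latter is represented by a path uniformly close to $[v_1,wv_2]$. Its first half lies in $U_{v_1}$, its second half in $U_{wv_2}$, and its midpoint in $U$. Joining the midpoint to $z$ inside $U\cap X$, we see that
$$
\beta_1\,T(x_1,w_1ww_2x_2)\,\beta_2^{-1}\in B_1\bd_wB_2 .
$$
By Proposition \ref{prop:basis}, the map \eqref{eq:mackey} is therefore surjective.

If $W_2=1$, then $\cC_w=\cC_2=\kk\cL$, and the source of \eqref{eq:mackey} is a sum of $[W:W_1]$ copies of $\cC_1$. Source and target are then free $\kk$-modules of rank $|W||\cL|$, so the surjection is bijective. This proves (1) for left modules. The case $W_1=1$ proves it for right modules.

In general, (1) applied to $W_m\subset W_1$ shows that $\cC_1\otimes_{\cC_w}\cC_2$ is free over $\kk$ of rank $[W_1:W_m]\,|W_2||\cL|=|W_1wW_2||\cL|$. The ranks agree again, and \eqref{eq:mackey} is bijective.
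\end{proof}

\section{Traces}

\subsection{The symmetrizing trace}

Let $D$ be a Hecke datum and $x\in X$. Since $G$ acts freely, $d(x,-gx)<\pi$ for $g\ne1$. By Theorem \ref{theo:straight}, the coefficient of $T(x,-x)=\rho_-$ is a linear form $\kappa_x$ on $\cH_D(x,-x)$ which \emph{vanishes on all paths of length less than $\pi$}. For $h\in\cH_D(x,x)$ we put
$$
\tau_x(h)=\kappa_x(h\rho_-).
$$
The elements $\bb_g$ based at $x$ form a basis, and $\tau_x(\bb_g)=\delta_{g,1}$.

\begin{proposition}\label{prop:trace}
For every path $\beta$ in $X/G$ from $x'$ to $x$, we have $\tau_{x'}(\beta h\beta^{-1})=\tau_x(h)$. Moreover $\tau_x$ is a symmetrizing trace.
\end{proposition}

\begin{proof}
The form $\tau_x$ depends only on the orbit of $x$. By subdivision it is enough to treat $\beta=[x',x]$ with $x'$ close to $x$. The equality is clear for $h=1$. For $g\ne1$, the element
$$
\beta\bb_g\beta^{-1}\rho_-=\beta\,T(x,-gx)\,(-\beta)^{-1}
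$$
is represented by a path of length less than $\pi$, so the equality holds for $h=\bb_g$. This proves the first assertion. Taking loops for $\beta$ shows that $\tau_x$ is a trace.

Choose $y\in X$ such that the angles $d(x,gy)$ are pairwise distinct and no $\alpha_H(gy)/\alpha_H(x)$ is real. The segments $u_g=[x,gy]$ form a basis of $\cH_D(x,y)$, and the segments $u'_g=[gy,-x]$ form a basis of $\cH_D(y,-x)$. The product $u_gu'_{g'}$ has length $d(x,gy)+\pi-d(x,g'y)$. Hence $\kappa_x(u_gu'_{g'})=0$ when $d(x,gy)<d(x,g'y)$.

The real half-plane $\R x+\R_{>0}\,gy$ lies in $X$. So $u_gu'_g=[x,z]\,T(z,-x)$, where $z=x+\delta gy$ is arbitrarily close to $x$. As the pair $(x,-x)$ is good, $\kappa_x(u_gu'_g)$ is a unit. The matrix $(\kappa_x(u_gu'_{g'}))$ is thus triangular with invertible diagonal, and the pairing $\cH_D(x,y)\times\cH_D(y,-x)\to\kk$ is perfect. Composing with fixed paths identifies it with $(h,h')\mapsto\tau_x(hh')$.
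\end{proof}

\begin{proof}[End of the proof of Theorem \ref{theo:A}]
The form $\tau$ vanishes on $\eps_\la\cC\eps_\mu$ for $\la\ne\mu$, and on $\eps_\la\cC\eps_\la=\cH_{D_\la}$ it is the trace just constructed. Conjugation by a braid above $w$ maps $\cH_{D_\la}$ to $\cH_{D_{w\la}}$. It is the isomorphism induced by $w:D_\la\to D_{w\la}$, followed by transport along a path from $wx_0$ to $x_0$. Both preserve the traces, so $\tau$ is invariant under conjugation by $B$. Since also $\tau(\eps_\la h)=\tau(h\eps_\la)$, it is a trace. Under \eqref{eq:marin} it is the sum of the matrix traces composed with the symmetrizing traces of the $\cH_{D_\la}$. Hence it is symmetrizing.
\end{proof}

\subsection{Restriction to parabolic subalgebras}

\begin{proof}[Proof of Theorem \ref{theo:B}, (3)]
We may assume that $W_1=W_v$ with $|v|=1$. By Proposition \ref{prop:trace} we may take $x_0=v+y$, with $y\in X_v$ small. Let $\bb'_w$, for $w\in W_1$, be the elements $\bb_w$ of the group $W_1$. We must show that $\tau(\eps_\la\bb'_w)=0$ for $w\ne1$. This is clear if $w\la\ne\la$. Otherwise, it suffices to represent $\bb'_w\rho_-$ by a path of length less than $\pi$.

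Represent $T(y,-wy)$ by a path $\eta$ in $X_v$ of constant norm $|y|$ and constant angular speed $l<\pi$. The image of $\bb'_w$ in $B$ is the path $v+\eta(t)$ followed by $v+e^{\ii\pi t}\eta(1)$. The map
$$
(t_1,t_2,t_3)\mapsto e^{-\ii\pi t_3}\big(v+e^{\ii\pi t_2}\eta(t_1)\big)
$$
sends $[0,1]^3$ to $X$, and sends an edge path from $(0,0,0)$ to $(1,1,1)$ to $\bb'_w\rho_-$. So $\bb'_w\rho_-$ is homotopic to the image $t\mapsto e^{-\ii\pi t}v+\eta(t)$ of the diagonal. The length of this path is
$$
\left(\frac{\pi^2+l^2|y|^2}{1+|y|^2}\right)^{1/2}<\pi. \qedhere
$$
\end{proof}

\subsection{The cocenter}\label{sect:cocenter}

Let $D$ be a Hecke datum and $g$ a unitary transformation of $V$. Write its distinct eigenvalues as $e^{\ii\theta_1},e^{\ii\theta_2},\dots$ with $\theta_j\in(-\pi,\pi]$. We order the \emph{angles} $\theta_j$ by increasing absolute value, the positive one coming first in case of a tie. Let $E_j$ be the corresponding eigenspaces, and let $g^t$ act on $E_j$ by $e^{\ii\theta_jt}$. For $H\in\cA$, let $j(H)$ be the least $j$ such that $E_j\not\subset H$. We call $x=\sum x_j$, with $x_j\in E_j$, \emph{adapted} to $g$ if
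$$
|\alpha_H(x_{j(H)})|>\sum_{j>j(H)}|\alpha_H(x_j)|\qquad\text{for all }H\in\cA .
$$
In that case the path $t\mapsto g^tx$ lies in $X$. We denote it by $\bc_g$.

The adapted vectors form a non-empty connected open set. Indeed, they lie in the set $Y$ defined by $\alpha_H(x_{j(H)})\ne0$ for all $H$, which is connected. The maps $x\mapsto\sum\delta^jx_j$, for $0<\delta\le1$, preserve adapted vectors, and for small $\delta$ they send any given compact subset of $Y$ to adapted vectors.

For $g\in G$ we move the base point of $\bc_g$ to $x_0$ along a path of $X$. This gives a braid above $g$, well defined up to conjugation by pure braids. Its conjugacy class depends only on that of $g$.

\begin{theorem}\label{theo:cocenter}
The $\bc_g$, for $g$ running over representatives of the conjugacy classes of $G$, form a basis of $\cH_D/[\cH_D,\cH_D]$.
\end{theorem}

The induction requires a twisted version. Let $\phi$ be a unitary transformation which normalizes $G$ and preserves $\cA$ and $P$. A \emph{$\phi$-loop} is a path in $X$ from a point $x$ to $gx$, for some $g\in G\phi$. It defines an element of $\cH_D(x,\phi x)$. Let $\Tr_\phi(D)$ be the quotient of $\bigoplus_{x\in X}\cH_D(x,\phi x)$ in which we identify $\phi$-loops that are freely homotopic or are translates of each other under $G$. Thus $\Tr_1(D)$ is the cocenter of $\cH_D$.

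We call $\phi$ \emph{generic} if no element of $G\phi$ has two eigenvalues, distinct or not, whose product is $1$. In particular $\pm1$ are then never eigenvalues, and there are no ties between angles.

\begin{proposition}\label{prop:twisted}
If $\phi$ is generic, then $\Tr_\phi(D)$ is spanned by the $\bc_g$, $g\in G\phi$.
\end{proposition}

\begin{proof}
We argue by induction on $\dim V$, the case $\cA=\emptyset$ being trivial. Let $M$ be the span of the $\bc_g$. Assume that some $\phi$-loop is not in $M$, and let $r$ be the infimum of the lengths of such loops. Consider the sequences of $\phi$-loops outside $M$ whose lengths tend to $r$ and whose base points are unit vectors. Let $\Sigma$ be the set of limit points of these base points. It is non-empty, and we choose $v\in\Sigma$ with $|\cA_v|$ minimal.

Apply Theorem \ref{theo:straight} to such a sequence and pass to a subsequence. We find $g\in G\phi$ and unit vectors $x_n\to v$ such that $T(x_n,gx_n)\notin M$ and $d(v,gv)\le r$. Represent $T(x_n,gx_n)$ by a path $\gamma_n$ of the form \eqref{eq:straight}, with $\delta\to0$. Then $\gamma_n$ converges in the $C^1$ topology to $\gamma(t)=(1-t)v+tgv$. By genericity $0<d(v,gv)<\pi$, so $\ell(\gamma_n)\to\ell(\gamma)=d(v,gv)$. It follows that $d(v,gv)=r$.

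\emph{Step 1: we have $\cA_v=\cA_{gv}$.} Moving the base point of $\gamma_n$ along $\gamma_n$ changes neither its class nor its length. Hence $\gamma(t)/|\gamma(t)|\in\Sigma$ for all $t$. For all but finitely many $t$ we have $\cA_{\gamma(t)}=\cA_v\cap\cA_{gv}$. The claim follows from the minimality of $|\cA_v|=|\cA_{gv}|$.

\emph{Step 2: $v$ is an eigenvector of $g$.} The intersection $Z$ of the hyperplanes in $\cA_v$ (with $Z=V$ if there are none) contains $v$, and is $g$-stable by Step 1. Let $u\in Z$. Choose a smooth function $\chi$ with $\chi(0)=1$, supported so close to $0$ that $\gamma(t)$ and $\gamma(1-t)$ lie on no hyperplane outside $\cA_v$ for $t$ in its support. Put $\psi(t)=\chi(t)u+\chi(1-t)gu$.

The equations of the hyperplanes in $\cA_v$ vanish on $\psi$. So, for $n$ large and $s$ in an interval around $0$ independent of $n$, the paths $\gamma_n+s\psi$ are freely homotopic $\phi$-loops in $X$. Their lengths are at least $r$. In the limit, $\ell(\gamma+s\psi)\ge r=\ell(\gamma)$.

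The radial projection of $\gamma$ is a geodesic. Its unit tangent vectors at the two ends are
$$
\nu_0=\frac{gv-(\cos r)v}{\sin r},\qquad \nu_1=\frac{(\cos r)gv-v}{\sin r}.
$$
The first variation formula gives $\Rea\langle gu,\nu_1\rangle=\Rea\langle u,\nu_0\rangle$ for all $u\in Z$. Since $g^{-1}\nu_1-\nu_0\in Z$, this vector is zero, that is, $gv+g^{-1}v=2(\cos r)v$. By genericity, only one of $e^{\pm\ii r}$ is an eigenvalue of $g$. Hence $gv=e^{\ii\theta}v$ with $\theta=\pm r$.

\emph{Step 3: reduction to $D_v$.} The restriction $\phi'$ of $g$ to $v^\perp$ preserves $D_v$ and is generic. Let $\eta$ be a $\phi'$-loop in $X_v$, from $y$ to $hy$ with $h\in G_vg$. For small $\delta>0$,
$$
J(\eta):t\mapsto e^{\ii\theta t}v+\delta\eta(t)
$$
is a $\phi$-loop in $X$, whose class does not depend on $\delta$. It is homotopic to $v+\delta\eta$ followed by $t\mapsto e^{\ii\theta t}v+\delta hy$, and the image of this last path in $X/G$ does not depend on $h$. So, by \eqref{eq:local}, $J$ induces a linear map $\Tr_{\phi'}(D_v)\to\Tr_\phi(D)$.

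Write $\gamma_n(t)=f_n(t)v+\eta_n(t)$ with $\eta_n=q\gamma_n$. Then $\eta_n$ is a $\phi'$-loop in $X_v$, and $\eta_n\to0$ uniformly. Also $f_n(1)=e^{\ii\theta}f_n(0)$, and $f_n(t)\to1-t+te^{\ii\theta}$ uniformly. As $|\theta|<\pi$, the linear homotopy from $f_n(t)$ to $e^{\ii\theta t}$ stays bounded away from $0$ for large $n$. Thus $\gamma_n=J(\eta_n)$ in $\Tr_\phi(D)$.

By induction, $\gamma_n$ is therefore a linear combination of loops
$$
t\mapsto e^{\ii\theta t}v+\delta h^ty=h^t(v+\delta y),\qquad h\in G_vg,
$$
where $y\in v^\perp$ is any vector adapted to $h|_{v^\perp}$ for $D_v$. We show that each of these loops lies in $M$.

If $\theta$ is the first angle of $h$ on $V$, then $v+\delta y$ is adapted to $h$ for small $\delta$. Indeed, the inequality for $H\in\cA_v$ is the one satisfied by $y$, and for $H\notin\cA_v$ the term $\alpha_H(v)$ dominates. The loop is then $\bc_h\in M$.

Otherwise the first angle of $h$ satisfies $|\theta_1|<r$, and $E_1\subset v^\perp$. We can choose $y$ with $y_1\ne0$ and the other components so small that $\sum\theta_j^2|y_j|^2<r^2|y|^2$. The loop then has length
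$$
\left(\frac{r^2+\delta^2\sum\theta_j^2|y_j|^2}{1+\delta^2|y|^2}\right)^{1/2}<r,
$$
so it lies in $M$ by the definition of $r$.

We conclude that $\gamma_n\in M$ for large $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:cocenter}]
For small $\delta>0$, the scalar $\phi=e^{-\ii\delta}$ is generic. Sending $\gamma(t)$ to $e^{\ii\delta t}\gamma(t)$ amounts to composing with a fixed rotation, and defines an isomorphism $\Tr_\phi(D)\to\Tr_1(D)$. The angles of $g\phi$ are the $\theta_j-\delta$, in the same order as those of $g$. So this isomorphism sends $\bc_{g\phi}$ to $\bc_g$, and the $\bc_g$ span by Proposition \ref{prop:twisted}.

The cocenter commutes with base change, so for independence we may again take indeterminate parameters. For each irreducible character $\chi$ of $G$, the map $\chi\circ\Phi_c$ is a trace on a specialization of $\cH_D$. For small $c$, the square matrix $(\chi(\Phi_c(\bc_g)))$ is close to the character table of $G$, hence invertible. So the coefficients of a relation between the $\bc_g$ vanish on an open set of parameters, and are zero.
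\end{proof}

\subsection{The center}

\begin{proof}[Proof of Theorem \ref{theo:C}]
The inclusion of a diagonal corner $A\subset\mathrm{Mat}_n(A)$ induces an isomorphism of cocenters. So the first assertion follows from \eqref{eq:marin} and from Theorem \ref{theo:cocenter} for the $D_\la$.

Since $\tau$ is symmetrizing, $z\mapsto\tau(z\,\cdot)$ is an isomorphism from $Z(\cC)$ to the module of traces on $\cC$, which is the dual of the cocenter. Hence $Z(\cC)$ has a basis $(z_{\la,w})$, characterized by the condition that $\tau(z_{\la,w}\,\eps_\mu\bc_{w'})$ is $1$ if $(\mu,w')=(\la,w)$ and $0$ for the other representatives. By this characterization, the basis over $\kk$ is the image of the basis over $R$.
\end{proof}

\section{Main examples}

\subsection{Hecke algebras}

Let $\bpi=\rho_+\rho_+$ be the full twist. Let $a\mapsto a^\vee$ be the involution of $R$ given by $a_{H,0}\mapsto a_{H,0}^{-1}$ and $a_{H,i}\mapsto-a_{H,0}^{-1}a_{H,m_H-i}$ for $i>0$. The \emph{canonical trace} of $\cH_R(W)$ is a symmetrizing trace $\tau$ which specializes to the usual trace of $\Z W$ and satisfies
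\begin{equation}\label{eq:bmm}
\tau(b^{-1})^\vee\,\tau(\bpi)=\tau(b\bpi)\qquad\text{for all } b\in B .
\end{equation}
There is at most one such trace \cite[\S 2]{BMM}.

\begin{proposition}\label{prop:canonical}
The trace of $\cH_R(W)$ defined by $\tau(\bb_w)=\delta_{w,1}$ is the canonical one.
\end{proposition}

\begin{proof}
Only \eqref{eq:bmm} remains to be checked. The formula $\mathbf a(ab)=a^\vee b^{-1}$, for $a\in R$ and $b\in B$, defines an anti-involution of $\cH_R(W)$. So the $\bb_w^{-1}$ form a basis, and both sides of \eqref{eq:bmm} extend to $R$-linear forms. They agree on $\bb_1=1$. For $w\neq1$ and $b=\bb_w^{-1}$, the left-hand side vanishes. The right-hand side is $\kappa_{x_0}(\bb_w^{-1}\rho_+)$, and $\bb_w^{-1}\rho_+=T(-x_0,wx_0)^{-1}$ is represented by a path of length less than $\pi$. So it vanishes too.
\end{proof}

Together with the theorems of the introduction, this gives the following. Statement (1) is the lifting conjecture of Malle and Michel \cite[Conjecture 2.6]{MM}.

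\begin{corollary}
Let $W$ be any finite complex reflection group.
\begin{enumerate}
\item The section $w\mapsto\bb_w$ of $B\to W$ gives a basis of $\cH_R(W)$ on which the canonical trace takes the values $\delta_{w,1}$.
\item The parabolic freeness conjecture, the parabolic trace conjecture and the Mackey formula hold for $\cH_R(W)$.
\item For each $h\in\cH_R(W)$ there are unique $f_{h,C}\in R$, indexed by the conjugacy classes $C$ of $W$, such that $h\equiv\sum_Cf_{h,C}\,\bc_C$ modulo commutators. Here $\bc_C=\bc_w$ for any $w\in C$.
\item If $(\bb_w^*)$ is the basis dual to $(\bb_w)$, the elements $\sum_wf_{\bb_w,C}\,\bb_w^*$ form a basis of the center of $\cH_\kk(W)$, for every $\kk$.
\end{enumerate}
\end{corollary}

\subsection{Finite Coxeter groups}

Let $W$ be real, and take $x_0$ in a real chamber. Except at its two ends, the imaginary part of the path $\bb_w$ is a positive multiple of $x_0$. This is the usual description of the positive lift of $w$ to the Artin group. So for the Iwahori--Hecke algebra Theorem \ref{theo:A} gives back the standard basis and trace.

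When $W=\mathfrak S_n$ and $\cL$ is the lattice of set partitions, $\cC_\kk(W,\cL)$ is the algebra of braids and ties (see \cite{MARIN}). The groups $N_\la$ are the products $\prod_i\mathfrak S_i\wr\mathfrak S_{n_i}$ with $\sum in_i=n$. Let $p$ be the partition function. Counting conjugacy classes, Theorem \ref{theo:C} shows that the center of this algebra is free, over every $\kk$, of rank the coefficient of $u^n$ in $\prod_{i,j\ge1}(1-u^{ij})^{-p(i)}$.

\subsection{Arbitrary finite linear groups}

Let $G$ be any finite unitary group, with a polynomial $P_H$ attached as above to each reflecting hyperplane. For every $g\neq1$ which is not a reflection, choose a non-reflecting hyperplane containing its fixed space. Add the orbits of these hyperplanes to the arrangement, with $P_H(u)=u-1$. We obtain a Hecke datum $D$, and $\cH_D$ is the version with non-formal parameters of Etingof's Hecke algebra of the orbifold $V/G$ \cite{ETINGOF}. By Theorem \ref{theo:straight}, Proposition \ref{prop:trace} and Theorem \ref{theo:cocenter}, it is free of rank $|G|$ and symmetric. Its center and cocenter are free, of rank the number of conjugacy classes of $G$.

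\end{document}
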